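\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\renewcommand{\a}{\alpha}
\renewcommand{\b}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\re}{Re}
\allowdisplaybreaks

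\begin{document}

\title{Coupled KPZ equations with slow and fast components and their dynamical exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We study the long time behavior of the multi-component coupled Kardar-Parisi-Zhang (KPZ) equation under the trilinear condition, for which Funaki and Hoshino \cite{FH} constructed global stationary solutions. All characteristic velocities of this equation coincide, so that its components are not expected to decouple. Nevertheless, simulations indicate the dynamical exponent $3/2$. We prove this up to an arbitrarily small error on open sets of coupling constants. Namely, for every $\e>0$, there are a number of components $d$ and a non-empty open set of trilinear couplings for which the relaxation time on the torus of length $L$ lies between $L^{3/2-\e}$ and $L^{3/2+\e}$, and the fluctuations of each component of the height lie between $t^{1/3-\e}$ and $t^{1/3+\e}$. The equation is kept fixed as $L$ and $t$ tend to infinity. The proof is a multiscale resolvent estimate, which uses neither an exact solution nor a comparison with a solvable model.
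\end{abstract}

\section{Introduction and main results}

\subsection{Coupled KPZ equation on a large torus}

Let $\T_L=\R/L\Z$ with $L\ge1$. The object of this paper is the system
\begin{equation}\label{eq:KPZ}
\partial_t h^\a=\tfrac12\partial_x^2h^\a+\tfrac12\Ga_{\a\b\ga}\partial_xh^\b\partial_xh^\ga+\xi^\a,\quad x\in\T_L,\quad 1\le\a\le d,
\end{equation}
where $\xi^1,\dots,\xi^d$ are independent space-time white noises and $\b,\ga$ are summed. We assume throughout the \emph{trilinear condition}, which says that the real tensor $\Ga$ is symmetric in its three indices. An equation with a general invertible noise matrix, under the corresponding condition of \cite{FH}, takes this form after a linear change of $h$.

Funaki and Hoshino \cite{FH} gave a meaning to \eqref{eq:KPZ} by renormalization. They proved that the tilt $u=\partial_xh$ is a Markov process which leaves invariant the law $\mu_L$ of the $\R^d$-valued white noise on $\T_L$ with zero spatial mean, and that it exists for all times when started from $\mu_L$. Hairer and Mattingly \cite{HM} extended the global existence to every initial value. These results are stated for $L=1$. The general case follows by diffusive scaling, which replaces $\Ga$ by $\sqrt L\,\Ga$.

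The equation \eqref{eq:KPZ} was introduced to describe fluctuations at large scales in systems with several conserved quantities \cite{EK,S}. The first question about it is therefore the value of the \emph{dynamical exponent} $z$, defined by the requirement that a fluctuation of wavelength $\ell$ relaxes in a time of order $\ell^z$. For $d=1$, one has $z=3/2$ and the height fluctuates on the scale $t^{1/3}$. This was proved by Bal\'azs, Quastel and Sepp\"al\"ainen \cite{BQS}, through the Cole-Hopf solution and the exclusion process.

For $d\ge2$, nonlinear fluctuating hydrodynamics \cite{S} predicts the exponents by assuming that modes with different velocities decouple. In \eqref{eq:KPZ} all velocities are zero, so that this assumption is not available. The same degeneracy occurs in the effective description of isotropic spin chains \cite{DGV}. For $d=2$, Roy, Dhar, Khanin, Kulkarni and Spohn \cite{R1} found $z=3/2$ numerically, with scaling functions different from the scalar one. They conjectured this value for all trilinear two-component couplings except those which leave one component free. See \cite{R2} for the resulting picture of a line of fixed points, and \cite{SKP} for simulations with more components.

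Much less has been proved. Gubinelli and Perkowski \cite{GP} constructed the generator, also for several components. Comparison with its symmetric part shows that the relaxation time is at most of order $L^2$. The resolvent method of Landim, Quastel, Salmhofer and Yau \cite{LQSY} needs no solvability, but in one dimension it has only placed the diffusivity between $t^{1/4}$ and $t^{1/2}$, while $z=3/2$ corresponds to $t^{1/3}$. Quastel and Valk\'o \cite{QV} reached $t^{1/3}$ for finite range exclusion processes by a comparison with a solvable one. No such reference model is known for a genuinely coupled system. Doyon \cite{D} derived $z\le3/2$ from an assumption on the clustering of three-point functions. Resolvent methods have given sharp results in two dimensions, where the corrections are logarithmic \cite{Y,CET,CMT}.

Our purpose is to bound $z$ from both sides, as close to $3/2$ as we wish, for open sets of couplings.

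\subsection{Slow and fast components}

We divide the indices into two non-empty groups, $\{1,\dots,d\}=I_1\sqcup I_2$, and put $V_a=\R^{I_a}$. The components of type $1$ will be slow and those of type $2$ will be fast. For $a,b,c\in\{1,2\}$, define
$$
\Ga^{a|bc}:V_a\to V_b\otimes V_c,\qquad
\Ga^{a|bc}v=\Big(\sum_{\a\in I_a}v_\a\Ga_{\a\b\ga}\Big)_{\b\in I_b,\,\ga\in I_c},
$$
and let $n_{a|bc}$ be its operator norm with respect to the Euclidean norms. Note that $n_{a|12}=n_{a|21}$.

For $B\ge2$ and $K\ge1$, we denote by $\cG(B,K)$ the set of symmetric tensors which satisfy the upper bounds
\begin{equation}\label{eq:upper}
\begin{aligned}
n_{1|11}&<K,& n_{1|12}&<KB^{1/2},& n_{1|22}&<KB^{3/4},\\
n_{2|11}&<KB,& n_{2|12}&<KB^{5/4},& n_{2|22}&<KB^{3/2},
\end{aligned}
\end{equation}
and the lower bounds
\begin{equation}\label{eq:lower}
|\Ga^{1|22}v|>K^{-1}B^{3/4},\qquad |\Ga^{2|11}v'|>K^{-1}B
\end{equation}
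for all unit vectors $v\in V_1$ and $v'\in V_2$. Thus each group is driven by the squares of the other one. The set $\cG(B,K)$ is open in the space of symmetric tensors.

It is also non-empty for suitable $I_1$ and $I_2$. Let $B$ be an integer, and take $I_2=\Z/(2B+1)\Z$ and $I_1=I_2\times\{1,\dots,B\}$. We regard $(i,j)\in I_1$ as the edge joining $i$ and $i+j$ in the complete graph on $I_2$. Define $\Ga$ by
\begin{equation}\label{eq:example}
\tfrac16\Ga_{\a\b\ga}u^\a u^\b u^\ga=\sum_{(i,j)\in I_1}\Big(B^{3/4}u^{(i,j)}u^iu^{i+j}+\tfrac12B^{1/2}u^i\big(u^{(i,j)}\big)^2\Big).
\end{equation}
Each $\Ga^{a|bc}$ sends distinct basis vectors to orthogonal vectors of equal length. These lengths are $B^{1/2}$, $\sqrt2B^{3/4}$, $B$ and $\sqrt2B^{5/4}$ for $1|12$, $1|22$, $2|11$ and $2|12$, respectively, and the other two blocks vanish. Hence $\Ga\in\cG(B,2)$, with $d=(2B+1)(B+1)$.

\begin{rem}
Suppose that a compact group acts irreducibly on $V_1$ and on $V_2$, and preserves $\Ga$. By Schur's lemma, each $\Ga^{a|bc}$ is then a multiple of an isometry. If $B=\dim V_1/\dim V_2$ and the blocks $111$ and $222$ vanish, the conditions \eqref{eq:upper} and \eqref{eq:lower} only fix the sizes of the two remaining blocks up to bounded factors. For example, one can take the spherical harmonics of degrees $4$ and $2$ on a sphere of high dimension, coupled by suitable multiples of the integral of their product. Note also that any given trilinear system can be inserted in \eqref{eq:example} as the block $111$, when $K$ and $B$ are large enough.
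\end{rem}

\subsection{Main results}

Let $u$ be the stationary tilt process and $T_t$ its semigroup on $L^2(\mu_L)$. The relaxation time is defined by
$$
\tau_L=\inf\{t\ge0\,;\ \Var_{\mu_L}(T_tF)\le\tfrac14\Var_{\mu_L}(F)\text{ for all }F\in L^2(\mu_L)\}.
$$

\begin{theo}\label{thm:1}
For every $\e>0$ and $K\ge1$, there exists $B_0=B_0(\e,K)$ with the following property. If $B\ge B_0$ and $\Ga\in\cG(B,K)$, then
\begin{equation}\label{eq:gap}
\Var_{\mu_L}(T_tF)\le C\exp\big(-cL^{-3/2-\e}t\big)\Var_{\mu_L}(F)
\end{equation}
for all $L\ge1$, $t\ge0$ and $F\in L^2(\mu_L)$. Moreover,
$$
cL^{3/2-\e}\le\tau_L\le CL^{3/2+\e}\qquad\text{for all }L\ge C.
$$
The positive constants $c$ and $C$ depend only on $\e$, $K$ and $B$.
\end{theo}

The same exponent governs every wavelength and every direction in $\R^d$. Let $\Z_L=\frac{2\pi}L\Z\setminus\{0\}$. For $k\in\Z_L$ and a unit vector $v\in\R^d$, we set
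$$
u^v_k(t)=L^{-1/2}\int_{\T_L}e^{-ikx}\,v\cdot u(t,x)\,dx,\qquad
\Delta^v_k(t)=\E|u^v_k(t)-u^v_k(0)|^2 .
$$
Since $\E|u_k^v|^2=1$, the real part of the two-point function of $v\cdot u$ in Fourier space is $1-\frac12\Delta_k^v(t)$.

\begin{theo}\label{thm:2}
In the setting of Theorem \ref{thm:1}, the following hold for all $L\ge1$, $k\in\Z_L$ and unit vectors $v$.\\
{\rm(1)} $\Delta_k^v(t)\le Ck^2(1+t)^{4/3+\e}$ for all $t\ge0$.\\
{\rm(2)} If $|k|\le1$, then $\E\big|\frac1t\int_0^tu_k^v(s)ds\big|^2\le C|k|^{-3/2-\e}t^{-1}$ for all $t>0$.\\
{\rm(3)} If $|k|\le c$, then $\Delta^v_k(t)\ge c|k|^\e$ for all $t\ge|k|^{-3/2}$.
\end{theo}

Thus, up to an error of order $\e$ in the exponent, the mode $k$ is frozen before the time $|k|^{-3/2}$ and averages out after it.

Our last result concerns the height. We subtract its spatial mean and put $\bar h(t,x)=h(t,x)-\frac1L\int_{\T_L}h(t,y)dy$, which does not depend on the renormalization constants.

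\begin{theo}\label{thm:3}
In the setting of Theorem \ref{thm:1}, for all unit vectors $v$, all $x\in\T_L$ and $C\le t\le L^{3/2}$,
$$
ct^{2/3-\e}\le\E\big|v\cdot\big(\bar h(t,x)-\bar h(0,x)\big)\big|^2\le Ct^{2/3+\e}.
$$
\end{theo}

By the example \eqref{eq:example}, for each $\e>0$ these three theorems apply to a non-empty open set of trilinear tensors in some finite dimension $d$.

\begin{rem}
If \eqref{eq:KPZ} is linearized by the Cole-Hopf transform as described in \cite{FH}, then the matrices $(\Ga_{\a\b\ga})_{\b\ga}$, $1\le\a\le d$, commute. This is a non-trivial polynomial condition on $\Ga$. Hence it fails for almost every element of our open sets.
\end{rem}

\begin{rem}
The mode coupling approximation \cite{BKS} is known in physics to become exact for certain models when $d\to\infty$ at fixed time \cite{DMKB}. Our order of limits is the opposite one. The tensor $\Ga$ is fixed, and the estimates hold for all large $L$ and $t$.
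\end{rem}

\begin{rem}
We do not prove that $z$ is exactly $3/2$ for a fixed $\Ga$. The error $\e$ tends to zero only as $B\to\infty$, which requires a growing number of components. In particular, the conjecture of \cite{R1} for $d=2$ is not settled here.
\end{rem}

\subsection{Notations and organization of the paper}

We fix $K\ge1$ and $\de\in(0,\frac1{10}]$, and put
$$
r=\tfrac12-\de .
$$
We will use $6^r\ge2$ and $16^r\ge3$. The notation $X\lesssim Y$ means $X\le CY$ with $C$ depending only on $\de$ and $K$. It is essential that this constant does not depend on $B$. When a dependence on $B$ is allowed, we write $X\lesssim_BY$. No constant depends on $d$, on $L$ or on the Galerkin cut-off.

The variables $k,p,q$ are called momenta and always belong to $\Z_L$. We repeatedly use
\begin{equation}\label{eq:sum}
\frac1L\sum_{|p|\le Q}|p|^{-\rho}\lesssim Q^{1-\rho},\qquad Q>0,\quad 0\le\rho\le2r.
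\end{equation}
Inner products are antilinear in the first variable.

In Section \ref{sec:2}, we explain the mechanism formally and describe the generator of the Galerkin approximation. Section \ref{sec:3} contains the bounds on its nonlinear part. The main resolvent estimate is proved in Section \ref{sec:4}. In Section \ref{sec:5}, we deduce Theorems \ref{thm:1}--\ref{thm:3} from it.

\section{Formal power counting and the generator}\label{sec:2}

\subsection{Preliminary consideration due to mode coupling}

This subsection is heuristic and is not used in the proofs. Suppose that a slow mode with momentum $k$ relaxes at the rate $|k|^{3/2}$, and a fast one at the rate $(B|k|)^{3/2}$. By \eqref{eq:lower}, a slow mode decays into a pair of fast modes. Second order perturbation theory gives the rate
$$
B^{3/2}k^2\int_{|p|\ge|k|}\frac{dp}{(B|p|)^{3/2}}\sim|k|^{3/2}.
$$
A fast mode decays into a pair of slow modes, at the rate
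$$
B^2k^2\int\frac{dp}{(B|k|)^{3/2}+|p|^{3/2}}\sim(B|k|)^{3/2}.
$$
Thus the supposed rates reproduce themselves. The bounds \eqref{eq:upper} are chosen so that the other decays do not destroy this picture.

A rigorous version of such a step loses a constant factor. For the scalar equation the main contribution comes from $|p|\sim|k|$, so that a constant is lost at every dyadic scale, and this changes the exponent by an amount of order one. In our case, the second integral is dominated by $|p|\sim B|k|$. Two consecutive steps therefore lead from a slow mode with momentum $k$ to slow modes with momentum $Bk$. If the loss is bounded independently of $B$, then the exponent changes only by $O(1/\log B)$.

Testing the resolvent equation against a pair of modes is the idea behind the lower bound of \cite{LQSY}. To iterate it indefinitely, we need a quantity which controls all Wiener chaoses at once and reproduces itself after the two steps. It is introduced in Section \ref{sec:2.3}.

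\subsection{Galerkin approximation}\label{sec:2.2}

Let $\psi$ be a smooth even function with values in $[0,1]$, supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. For a positive $N\in\Z_L$, put $\chi(p,q)=\psi(\frac pN)\psi(\frac qN)\psi(\frac{p+q}N)$. The Galerkin approximation $u^N$ of \cite{FH} has Fourier coefficients which solve
\begin{equation}\label{eq:galerkin}
du_k^\a=-\frac{k^2}2u^\a_k\,dt+\frac{ik}{2\sqrt L}\sum_{p+q=k}\chi(p,q)\Ga_{\a\b\ga}u_p^\b u_q^\ga\,dt+ik\,dw_k^\a .
\end{equation}
Here $w_k^\a=\overline{w_{-k}^\a}$ are standard complex Brownian motions. The modes $|k|\le N$ form a closed finite dimensional system. We use the following facts from \cite[Section 5]{FH}.

\begin{theo}[Lemma 5.4, Proposition 5.5 and Theorems 5.6, 5.7 of \cite{FH}]\label{thm:FH}
The process $u^N$ is global and leaves $\mu_L$ invariant. Its nonlinear drift is divergence free and orthogonal to $u$. If $u^N(0)=u(0)$ has the law $\mu_L$ and is independent of the noise, then $u^N\to u$ in probability as $N\to\infty$, locally uniformly in time, as distributions on $\T_L$.
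\end{theo}

Until Section \ref{sec:5.3}, we work only with the stationary system of the modes $|k|\le N$. We denote by $\ip\cdot\cdot$ and $\|\cdot\|$ the inner product and the norm of the complex $L^2$-space of its Gaussian invariant measure, and by $\cL$ its generator on this space.

We describe $\cL$ in the Fock space representation, as in \cite{GP}. For $j=(\a,k)$, let $D_j=D_k^\a=\partial/\partial u_k^\a$. Then $[D_j,D_{j'}^*]=\de_{jj'}$, and the multiplication by $u_k^\a$ is $(D_k^\a)^*+D_{-k}^\a$. The polynomials $\prod_j(D_j^*)^{\nu_j}1$ form an orthogonal basis. We call them \emph{states}, and say that such a state contains $\nu_j$ \emph{particles} $j$. On polynomials,
$$
\cL=-\cS+\cA,\qquad \cS=\tfrac12\sum_{\a,k}k^2(D_k^\a)^*D_k^\a,\qquad \cA=\cA_+-\cA_+^*,
$$
where $\cA_+=\sum_{a,b,c}\cA^{a|bc}$ and
\begin{equation}\label{eq:channel}
\cA^{a|bc}=\frac i{2\sqrt L}\sum_{\a\in I_a,\,\b\in I_b,\,\ga\in I_c}\ \sum_{p+q=k}k\,\chi(p,q)\,\Ga_{\a\b\ga}(D_p^\b)^*(D_q^\ga)^*D_k^\a .
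\end{equation}
Indeed, we expand the product $u_p^\b u_q^\ga$ in the drift and symmetrize by the trilinear condition. The terms with three annihilation operators cancel, since their momenta add up to zero. The terms with two of them give $-\cA_+^*$. We call $a|bc$ a \emph{channel}, the particle $(\a,k)$ the \emph{parent}, and the two other particles the \emph{daughters}.

We put $\|f\|_1^2=\sum_{\a,k}k^2\|D_k^\a f\|^2$. When one of $G$ and $f$ is a polynomial, expressions such as $\ip G{\cA f}$ are defined by letting the operator act on the polynomial.

\begin{lemm}\label{lem:domain}
If $f\in\Dom(\cL)$ and $G$ is a polynomial, then
$$
\ip G{\cL f}=-\ip G{\cS f}+\ip G{\cA f},\qquad \tfrac12\|f\|_1^2\le-\re\ip f{\cL f}.
$$
\end{lemm}

\begin{proof}
Both statements hold for $f\in C_c^\infty$ by integration by parts, so it suffices to show that $C_c^\infty$ is a core. Let $g$ be orthogonal to $(1-\cL)C_c^\infty$. By elliptic regularity, $g$ is smooth and $(1+\cS+\cA)g=0$. Take a smooth radial cut-off $\zeta$ at the radius $R$. Since the nonlinear drift is tangent to spheres, we have $\cA\zeta=0$, and hence $\re\ip{\zeta^2g}{\cA g}=0$. Moreover, $\re\ip{\zeta^2g}{\cS g}\ge-C_NR^{-2}\|g\|^2$. Therefore $\|\zeta g\|^2\le C_NR^{-2}\|g\|^2$, and $g=0$ follows as $R\to\infty$.
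\end{proof}

\subsection{Levels}\label{sec:2.3}

Let $B_1=1$ and $B_2=B$. The \emph{size} of a particle $j=(\a,k)$ with $\a\in I_a$ is
$$
e_j=B_a|k|.
$$
When the type is clear, we also write $e_k$. We define
$$
H=\sum_je_j^rD_j^*D_j,\qquad \Pi_E=1_{\{H\le E^r\}},\quad E>0,
$$
and call $H^{1/r}$ the \emph{level}. The range of $\Pi_E$ is a finite dimensional space of polynomials, and its states contain only particles of size at most $E$. If $g=\Pi_Eg$, $\rho\ge r$ and $E'>0$, then
\begin{align}
\sum_{e_j\le E'}e_j^\rho\|D_jg\|^2&\le(E\wedge E')^{\rho-r}E^r\|g\|^2,\label{eq:one}\\
\sum_{j,j'}(e_je_{j'})^r\|D_jD_{j'}g\|^2&\le E^{2r}\|g\|^2.\label{eq:two}
\end{align}

The quantity which we iterate is
\begin{equation}\label{eq:W}
W_a(E;f)^2=\sum_{\a\in I_a}\sum_{|k|\le E}(B_ak)^2\|\Pi_ED_k^\a f\|^2,\qquad W^2=W_1^2+W_2^2 .
\end{equation}
It measures the gradient of $f$ after a restriction on the level of the \emph{remaining} particles. A fast particle removed in \eqref{eq:W} may have a size as large as $BE$. This will allow us to control the channel $2|11$.

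Clearly, $W_a$ is non-decreasing in $E$, vanishes for $E<2\pi/L$, and satisfies $W(E;f)\le B\|f\|_1$. If $R$ is an orthogonal projection onto a span of states, then $W_a(E;Rf)\le W_a(E;f)$.

\section{Estimates on the nonlinear term}\label{sec:3}

In this section we use only the upper bounds \eqref{eq:upper}.

\subsection{A bilinear inequality}

For a set $\cP$ of pairs $(p,q)$, let $\cA_\cP^{a|bc}$ be the operator \eqref{eq:channel} with the sum restricted to $\cP$.

\begin{lemm}\label{lem:basic}
Let $m$ be a positive function on $\cP$, and put
$$
I(k)=\frac1L\sum_{(p,q)\in\cP,\ p+q=k}\frac1{m(p,q)}.
$$
Suppose that all $D_k^\a g$, or all $D_p^\b D_q^\ga g'$ with $(p,q)\in\cP$, belong to the range of $\Pi_\La$. Then
$$
|\ip{g'}{\cA_\cP^{a|bc}g}|^2\le
\Big(\sum_{\a,k}n_{a|bc}^2k^2I(k)\|\Pi_\La D_k^\a g\|^2\Big)
\Big(\sum_{\b,\ga}\sum_{(p,q)\in\cP}m(p,q)\|\Pi_\La D_p^\b D_q^\ga g'\|^2\Big),
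$$
where $\a\in I_a$, $\b\in I_b$ and $\ga\in I_c$.
\end{lemm}

\begin{proof}
The pairing is a sum of terms $\ip{D_p^\b D_q^\ga g'}{D_k^\a g}$, in which $\Pi_\La$ can be inserted on both sides. For fixed momenta, we have
$$
\Big|\sum_{\a,\b,\ga}\Ga_{\a\b\ga}\ip{X_{\b\ga}}{Y_\a}\Big|\le n_{a|bc}\Big(\sum_{\b,\ga}\|X_{\b\ga}\|^2\Big)^{1/2}\Big(\sum_\a\|Y_\a\|^2\Big)^{1/2}.
$$
It remains to use $0\le\chi\le1$ and the Cauchy-Schwarz inequality in $(p,q)$.
\end{proof}

The first choice of $\cP$ and $m$ that we need is
\begin{equation}\label{eq:choice}
\cP=\{e_p\le\La,\ e_q\le\La\},\qquad m(p,q)=(e_pe_q)^r .
\end{equation}
If $g'=\Pi_\La g'$, then the restriction to $\cP$ does not change the pairing, and by \eqref{eq:two} the second factor in Lemma \ref{lem:basic} is at most $\La^{2r}\|g'\|^2$. The Cauchy-Schwarz inequality and \eqref{eq:sum} give
\begin{equation}\label{eq:I1}
I(k)\lesssim(B_bB_c)^{-1/2}\La^{1-2r}.
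\end{equation}
Suppose that $|k|>2\La/B$. Then $I(k)=0$ if both daughters are fast. If exactly one of them is fast, then the slow one has a momentum of modulus at least $|k|/2$, and therefore
\begin{equation}\label{eq:I2}
I(k)\lesssim B^{-1}|k|^{-r}\La^{1-r}.
\end{equation}

\subsection{Transitions below a given level}

\begin{lemm}\label{lem:same}
For every $\La>0$, we have $\|\Pi_\La\cA\Pi_\La\|\lesssim\La^{3/2}$.
\end{lemm}

\begin{proof}
We apply Lemma \ref{lem:basic} to each channel with the choice \eqref{eq:choice}, for $g$ and $g'$ in the range of $\Pi_\La$. Only parents with $e_k\le\La$ contribute. We claim that
\begin{equation}\label{eq:claim}
n_{a|bc}^2k^2I(k)\lesssim e_k^{3/2}\La^{3/2-2r}.
\end{equation}

If $a=2$, or if the channel is $1|11$, then $n_{a|bc}^2(B_bB_c)^{-1/2}\lesssim B_a^2$ by \eqref{eq:upper}. Hence \eqref{eq:I1} bounds the left hand side of \eqref{eq:claim} by a constant times $e_k^2\La^{1-2r}$, which suffices.

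In the other channels, $a=1$ and $n_{a|bc}^2(B_bB_c)^{-1/2}\lesssim B^{1/2}$. For $|k|\le2\La/B$, we have $B^{1/2}\lesssim(\La/|k|)^{1/2}$, and \eqref{eq:claim} follows from \eqref{eq:I1}. For $|k|>2\La/B$, only the channels $1|12$ and $1|21$ contribute. Then \eqref{eq:I2} gives $n_{1|12}^2I(k)\lesssim(\La/|k|)^r\La^{1-2r}$, which implies \eqref{eq:claim} since $r<1/2$.

By \eqref{eq:claim} and \eqref{eq:one}, we obtain
$$
|\ip{g'}{\cA^{a|bc}g}|^2\lesssim\La^{3-2r}\|g\|^2\cdot\La^{2r}\|g'\|^2 .
$$
The same bound holds for the adjoint.
\end{proof}

\subsection{Transitions between distant levels}

The next lemma shows that transitions from much higher levels are small, except for those in the channel $2|11$.

\begin{lemm}\label{lem:far}
Let $x\ge128$, $G=\Pi_\La G$ and $\Pi_{x\La}g=0$. Assume that
$$
W(E;g)\le ZE^{1/4-\de}\qquad\text{for all }E\ge\La .
$$
Then we have
\begin{align}
|\ip G{(\cA-\cA^{2|11})g}|&\lesssim(x^{-1/5}+B^{-\de})Z\La^{3/4-\de}\|G\|,\label{eq:far1}\\
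|\ip G{\cA^{2|11}g}|&\lesssim Z\La^{3/4-\de}\|G\|.\label{eq:far2}
\end{align}
\end{lemm}

\begin{proof}
Recall that $\ip G{\cA g}=\ip G{\cA_+g}-\ip{\cA_+G}g$.

\emph{Step 1: the parent belongs to $g$.} We apply Lemma \ref{lem:basic} to $\ip G{\cA^{a|bc}g}$ with the choice \eqref{eq:choice}. Since $6^r\ge2$, we have $\Pi_\La D_jg=0$ unless $e_j>x\La/6$. On the other hand, $|k|\le2\La$, and $|k|\le2\La/B$ if both daughters are fast. Therefore only the channels $2|11$, $2|12$ and $2|21$ contribute.

For $2|11$, the bound \eqref{eq:I1} gives
$$
|\ip G{\cA^{2|11}g}|\lesssim\La^{1/2}W_2(2\La;g)\|G\|,
$$
which proves \eqref{eq:far2}. For the other two channels, we have $|k|>x\La/(6B)$. By \eqref{eq:I2},
$$
n_{2|12}^2I(k)\lesssim B^{3/2+r}x^{-r}\La^{1-2r}\le B^2x^{-r}\La^{1-2r}.
$$
Their contribution is thus at most a constant times $x^{-r/2}\La^{1/2}W_2(2\La;g)\|G\|$. This is bounded by the right hand side of \eqref{eq:far1}, because $r/2\ge1/5$.

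\emph{Step 2: the parent belongs to $G$.} We now consider $\ip g{\cA^{a|bc}G}$, so that $e_k\le\La$. Since $16^r\ge3$, we have $\Pi_\La D_p^\b D_q^\ga g=0$ unless $e_p\vee e_q\ge x\La/16$. By symmetry, it suffices to treat the pairs with $e_q\le e_p$. We divide them into the sets
$$
\cP_y=\{e_q\le e_p,\ y\La\le e_p<2y\La\},
$$
where $y$ is a power of $2$ and $y>x/32\ge4$. We use Lemma \ref{lem:basic} on $\cP_y$ with $m(p,q)=(e_q\wedge\La)^r$.

We first estimate the factor containing $g$. The operator
$$
\sum_{e_j\le2y\La}(e_j\wedge\La)^rD_j^*\Pi_\La D_j
$$
is diagonal in the basis of states. It vanishes on a state unless the removal of some particle of size at most $2y\La$ leaves a level at most $\La$. In that case, the state has a level at most $12y\La$ and the eigenvalue is at most $2\La^r$. Applying this to $D_p^\b g$, we get
\begin{equation}\label{eq:gside}
\sum_{\b,\ga}\sum_{(p,q)\in\cP_y}m(p,q)\|\Pi_\La D_p^\b D_q^\ga g\|^2\le2\La^r(y\La)^{-2}W(12y\La;g)^2 .
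\end{equation}

We next estimate $I(k)$. Put $Q=y\La/B_b$, so that $Q\le|p|<2Q$.
\begin{itemize}
\item If $b=c$, then \eqref{eq:sum} gives $I(k)\lesssim Q\La^{-r}$.
\item The case $b=1$, $c=2$ does not occur. Indeed, it would give $e_q\ge B(|p|-\La)\ge\frac34B|p|>e_p$.
\item Let $b=2$ and $c=1$. If $|k|\ge4Q$, then $|q|\ge|k|/2$, and otherwise $|q|\le6Q$. In both cases, \eqref{eq:sum} gives $I(k)\lesssim Q\big((|k|\vee Q)\wedge\La\big)^{-r}$. In particular, $I(k)\lesssim Q|k|^{-r}$ and $I(k)\lesssim Q(\La/B)^{-r}$.
\end{itemize}
In the last case, we use the first bound for a slow parent and the second one for a fast parent. Together with \eqref{eq:upper} and $r<1/2$, this yields
$$
\La^rn_{a|bc}^2k^2I(k)\lesssim
\begin{cases}
y\La\,e_k^2&\text{for }1|11,\ 2|11,\ 2|21,\ 2|22,\\
y\La^{1+r}e_k^{2-r}&\text{for }1|21,\\
B^{1/2}y\La\,e_k^2\,1_{\{e_k\le4y\La/B\}}&\text{for }1|22.
\end{cases}
$$
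We multiply by $\|D_k^\a G\|^2$ and sum by means of \eqref{eq:one}. Up to a constant, the result is at most $y\La^3\|G\|^2$ in the first two lines, and at most $B^{1/2}(1\wedge\frac yB)^{2-r}y\La^3\|G\|^2$ in the third one. Combining this with \eqref{eq:gside}, we obtain
$$
|\ip g{\cA_{\cP_y}^{a|bc}G}|\lesssim\kappa(y)\,y^{-\de}Z\La^{3/4-\de}\|G\|,
$$
where
$$
\kappa(y)=y^{-1/4}+\min\big\{(y/B)^{1/2},(B/y)^{1/4}\big\}.
$$
The sum of $\kappa(y)y^{-\de}$ over the dyadic $y>x/32$ is at most a constant times $x^{-1/4}+B^{-\de}$. This completes the proof of \eqref{eq:far1}.
\end{proof}

\section{The resolvent estimate}\label{sec:4}

For $E_0>0$, we put
$$
\|F\|_{*,E_0}=\sup_{E\ge E_0}E^{-3/4}\|\Pi_EF\|.
$$
The following proposition is the core of the paper. It improves the trivial bound $W(E;f)\le B\|f\|_1$ by the factor $E^{1/4-\de}$ at all levels $E\le1$. The power $1/4$ corresponds to $z=3/2$.

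\begin{prop}\label{prop:main}
There exist $B_0$ and $N_0$, depending only on $\de$ and $K$, such that the following holds for $B\ge B_0$, $\Ga\in\cG(B,K)$ and $N\ge N_0$. Let $f\in\Dom(\cL)$, $E_0>0$ and $\zeta\in\mathbb C$ with $|\zeta|\le E_0^{3/2}$. Put $F=(\zeta-\cL)f$. Then
$$
W(E;f)\lesssim_BE^{1/4-\de}\big(\|f\|_1+\|F\|_{*,E_0}\big)\qquad\text{for all }E\ge E_0 .
$$
\end{prop}

In the rest of this section, we write $W_a(E)=W_a(E;f)$ and
$$
\Theta=\|f\|_1+\|F\|_{*,E_0},\qquad Z_a=\sup_{E\ge E_0}E^{\de-1/4}W_a(E),\qquad Z=Z_1+Z_2 .
$$
These quantities are finite by Lemma \ref{lem:domain}. The two inequalities of the next lemma correspond to the two steps in Section 2.1.

\begin{lemm}\label{lem:steps}
Let $M\ge4$, $x\ge128$ and $N\ge8M$. Then
\begin{align}
Z_1&\le C_1B^{-\de}Z+C_2\Theta,\label{eq:slow}\\
Z_2&\le C_1M^{1/4}\big\{x^2Z_1+(M^{-1/2}+x^{-1/5}+B^{-\de})Z\big\}+C_2\Theta.\label{eq:fast}
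\end{align}
Here $C_1$ depends only on $\de$ and $K$, while $C_2$ may depend also on $B$ and $M$.
\end{lemm}

\begin{proof}
For $E>1$, we have $E^{\de-1/4}W_a(E)\le B\Theta$. For $E<2\pi/L$, we have $W_a(E)=0$. We may therefore fix $E$ with $E_0\vee\frac{2\pi}L\le E\le1$. We also fix a type $a$, and let $b$ be the other type.

\emph{Step 1: the test function.} We call the \emph{window} the set of particles of type $b$ whose momentum satisfies $ME\le|p|\le4ME$. Let $\cP$ be the set of pairs of such momenta with $|p+q|\le E$. Since $N\ge8M$, we have $\chi=1$ on $\cP$. Define
$$
G=\frac i{2\sqrt L}\sum_{\a\in I_a,\ \b,\ga\in I_b}\ \sum_{(p,q)\in\cP,\ k=p+q}k\,\Ga_{\a\b\ga}(D_p^\b)^*(D_q^\ga)^*\Pi_ED_k^\a f .
$$
The states in the range of $\Pi_E$ have no particle in the window. Hence every state occurring in $G$ consists of exactly two particles in the window and a remainder of level at most $E$. In particular,
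$$
G=\Pi_\La G,\qquad\text{where}\quad\La=64B_bME .
$$
The commutation relations give
$$
\|G\|^2=\frac1{2L}\sum_{(p,q)\in\cP,\ k=p+q}k^2\sum_{\b,\ga\in I_b}\Big\|\sum_{\a\in I_a}\Ga_{\a\b\ga}\Pi_ED_k^\a f\Big\|^2 .
$$
For each $|k|\le E$, all $p\in[2ME,3ME]$ occur in this sum. There are at least $LME/(4\pi)$ of them. Therefore \eqref{eq:lower} implies
\begin{equation}\label{eq:normG}
\|G\|\gtrsim
\begin{cases}
B^{3/4}(ME)^{1/2}W_1(E),&a=1,\\
(ME)^{1/2}W_2(E),&a=2.
\end{cases}
\end{equation}

\emph{Step 2: the main term.} Let $R$ be the projection onto the states with at least one particle in the window. Starting from a state with no such particle, $\cA$ can reach a state of $G$ only by creating both particles in the window as daughters. The parent then has momentum $|k|\le E$, and the remainder has level at most $E$. Thus
$$
\ip G{\cA(1-R)f}=\ip G{\cA^{a|bb}_\cP f}+\ip G{\cA_\cP^{b|bb}f}.
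$$
The first term equals $\|G\|^2$ by the definition of $G$. To the second one we apply Lemma \ref{lem:basic}, with $m=1$ and the projection $\Pi_E$. Since $I(k)\lesssim ME$ and $n_{b|bb}\le KB_b^{3/2}$, we get
$$
|\ip G{\cA_\cP^{b|bb}f}|\lesssim\La^{1/2}W_b(E)\|G\|\le Z_b\La^{3/4-\de}\|G\|.
$$
By Lemma \ref{lem:domain}, we have $\ip G{\cA f}=\zeta\ip Gf+\ip G{\cS f}-\ip GF$. Consequently,
\begin{equation}\label{eq:master}
\begin{aligned}
\|G\|^2\lesssim{}&Z_b\La^{3/4-\de}\|G\|+|\zeta|\,|\ip Gf|\\
&+|\ip G{\cS f}|+|\ip GF|+|\ip G{\cA Rf}|.
\end{aligned}
\end{equation}

\emph{Step 3: the low levels.} The particles in the window have size at least $\La/64$. Hence, for $y\ge1$,
\begin{equation}\label{eq:window}
\begin{aligned}
\|R\Pi_{y\La}f\|^2&\le\sum_{j\text{ in the window}}\|\Pi_{y\La}D_jf\|^2\\
&\lesssim\La^{-2}W_b(y\La)^2\le y^{1/2}\La^{-3/2-2\de}Z_b^2 .
\end{aligned}
\end{equation}
Since $G=R\Pi_\La G$ and $|\zeta|\le\La^{3/2}$, this gives
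$$
|\zeta|\,|\ip Gf|\lesssim Z_b\La^{3/4-\de}\|G\|.
$$
By \eqref{eq:one}, we have $\|G\|_1\le\La\|G\|$. As $\La\le64BM$, it follows that
$$
|\ip G{\cS f}|+|\ip GF|\le(\La+\La^{3/4})\Theta\|G\|\le C_{B,M}\Theta\La^{3/4-\de}\|G\|.
$$
For the last term of \eqref{eq:master}, we write
$$
Rf=R\Pi_{x\La}f+g,\qquad g=R(1-\Pi_{x\La})f.
$$
Lemma \ref{lem:same} and \eqref{eq:window} yield
$$
|\ip G{\cA R\Pi_{x\La}f}|\lesssim x^2Z_b\La^{3/4-\de}\|G\|.
$$
Moreover, $g$ satisfies the assumptions of Lemma \ref{lem:far}. Collecting these estimates, we arrive at
\begin{equation}\label{eq:collected}
\begin{aligned}
\|G\|^2\lesssim{}&\big\{x^2Z_b+(x^{-1/5}+B^{-\de})Z+C_{B,M}\Theta\big\}\La^{3/4-\de}\|G\|\\
&+|\ip G{\cA^{2|11}g}|.
\end{aligned}
\end{equation}

\emph{Step 4: slow components.} For $a=1$, we use the above with $M=4$ and $x=128$, so that $\La=256BE$. We bound the last term of \eqref{eq:collected} by \eqref{eq:far2}. Then \eqref{eq:normG} gives
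$$
B^{3/4}E^{1/2}W_1(E)\lesssim(Z+C_B\Theta)(BE)^{3/4-\de}.
$$
This proves \eqref{eq:slow}.

\emph{Step 5: fast components.} For $a=2$, we have $\La=64ME$, and we need a better bound than \eqref{eq:far2}. The window now consists of slow particles. Hence, after the removal of a fast parent, every state of $g$ still contains a particle in the window. It follows that the two daughters in $\ip G{\cA^{2|11}g}$ cannot both be in the window. One of them belongs to the remainder of $G$, and has a momentum of modulus at most $E$.

We therefore apply Lemma \ref{lem:basic} to the pairs with $|p|\wedge|q|\le E$ and $|p|\vee|q|\le\La$, with
$$
m(p,q)=(|p|\wedge E)^r(|q|\wedge E)^r .
$$
On the states of $G$, we have $\sum_j(e_j\wedge E)^rD_j^*D_j\le3E^r$. Thus the factor containing $G$ is at most $9E^{2r}\|G\|^2$. The Cauchy-Schwarz inequality and \eqref{eq:sum} give $I(k)\lesssim E^{1-2r}$. Since $|k|\le2\La$ and $n_{2|11}\le KB$, we conclude that
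$$
|\ip G{\cA^{2|11}g}|\lesssim E^{1/2}W_2(2\La)\|G\|\lesssim M^{-1/2}Z\La^{3/4-\de}\|G\|.
$$
We insert this in \eqref{eq:collected} and use \eqref{eq:normG}. Noting that
$$
\La^{3/4-\de}(ME)^{-1/2}\lesssim M^{1/4}E^{1/4-\de},
$$
we obtain \eqref{eq:fast}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
We choose the parameters in the following order. First take $M\ge4$ such that $C_1M^{-1/4}\le\frac18$, and put $N_0=8M$. Next take $x\ge128$ such that $C_1M^{1/4}x^{-1/5}\le\frac18$. Finally take $B_0\ge2$ such that
$$
C_1B_0^{-\de}\big(1+M^{1/4}+C_1M^{1/4}x^2\big)\le\tfrac14 .
$$
We substitute \eqref{eq:slow} in \eqref{eq:fast} and add the two inequalities. This gives $Z\le\frac12Z+C\Theta$, with $C$ depending only on $\de$, $K$ and $B$. Since $Z$ is finite, the conclusion follows.
\end{proof}

\section{Relaxation and fluctuations under the stationary measure}\label{sec:5}

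From now on we assume that $B\ge B_0$, $\Ga\in\cG(B,K)$ and $N\ge N_0$. By Lemma \ref{lem:domain}, if $F=(\zeta-\cL)f$, then
\begin{equation}\label{eq:energy}
(\re\zeta)\|f\|^2+\tfrac12\|f\|_1^2\le\re\ip Ff .
\end{equation}

\subsection{The resolvent on the imaginary axis}

\begin{prop}\label{prop:gap}
For all $\om\in\R$ and all $f\in\Dom(\cL)$ with mean zero,
$$
\|f\|\lesssim_BL^{3/2+2\de}\|(i\om-\cL)f\|.
$$
\end{prop}

\begin{proof}
Put $F=(i\om-\cL)f$ and $E_0=|\om|^{2/3}\vee\frac{2\pi}L$. By \eqref{eq:energy},
\begin{equation}\label{eq:Theta}
\Theta:=\|f\|_1+\|F\|_{*,E_0}\lesssim(\|F\|\|f\|)^{1/2}+L^{3/4}\|F\|.
\end{equation}
Let $\theta\in(0,1)$ be a constant to be chosen. By Proposition \ref{prop:main} and the monotonicity of $W$,
\begin{equation}\label{eq:Wtheta}
W(E;f)\le C_{B,\theta}\Theta E^{1/4-\de}\qquad\text{for all }E\ge\theta E_0 .
\end{equation}

We first consider the levels above $\theta E_0$. Every particle has size at least $1/L$. Hence a state with level larger than $E$ satisfies $\sum_j\nu_je_j^2\ge L^{r-2}E^r$. It follows that, for $E\ge\theta E_0$,
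$$
\|(\Pi_{2E}-\Pi_E)f\|^2\le L^{2-r}E^{-r}W(2E;f)^2\le C_{B,\theta}L^{3/2+\de}E^{-\de}\Theta^2 .
$$
Summing over $E=2^n\theta E_0$, $n\ge0$, we get
\begin{equation}\label{eq:high}
\|(1-\Pi_{\theta E_0})f\|\le C_{B,\theta}L^{3/4+\de}\Theta .
\end{equation}

We next consider $G=\Pi_{\theta E_0}f$. Since $f$ has mean zero, $G$ vanishes unless $\theta E_0\ge2\pi/L$. In that case $|\om|=E_0^{3/2}$. We pair the equation with $G$ and take the imaginary part. As $\ip G{\cS f}$ is real, we obtain
$$
|\om|\|G\|^2\le\|G\|\|F\|+|\ip G{\cA f}|.
$$
We split $f$ at the level $128\theta E_0$. The lower part is estimated by Lemma \ref{lem:same}, and the upper part by Lemma \ref{lem:far} and \eqref{eq:Wtheta}. This gives
$$
|\ip G{\cA f}|\le\big\{C(\theta E_0)^{3/2}\|f\|+C_{B,\theta}E_0^{3/4-\de}\Theta\big\}\|G\|,
$$
with $C$ independent of $\theta$. We choose $\theta$ so that $C\theta^{3/2}\le\frac12$. Since $E_0\ge1/L$, we find
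$$
\|G\|\le\tfrac12\|f\|+L^{3/2}\|F\|+C_BL^{3/4+\de}\Theta .
$$
Together with \eqref{eq:high}, this shows $\|f\|\lesssim_BL^{3/2}\|F\|+L^{3/4+\de}\Theta$. The assertion follows from \eqref{eq:Theta} and Young's inequality.
\end{proof}

\subsection{Fourier modes}

For a square integrable function $g$, let $\varrho_g$ be the spectral measure of the stationary process $g(u(t))$. Thus $\ip g{e^{t\cL}g}=\int e^{i\om t}\varrho_g(d\om)$ for $t\ge0$, and
\begin{equation}\label{eq:poisson}
\re\ip g{(\la+i\om-\cL)^{-1}g}=\int\frac\la{\la^2+(\om-\om')^2}\,\varrho_g(d\om'),\qquad\la>0 .
\end{equation}
For $0\le t\le T$, we have $4\om^{-2}\sin^2(\om t/2)\le5T^2/(1+T^2\om^2)$. Consequently,
\begin{equation}\label{eq:additive}
\E\Big|\int_0^tg(u(s))ds\Big|^2\le5T\re\ip g{(T^{-1}-\cL)^{-1}g}.
\end{equation}

We fix a unit vector $v$ and a momentum $|k|\le N$. In this subsection, $u_k^v$ and $\Delta_k^v$ refer to the Galerkin system.

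\begin{lemm}\label{lem:upper}
For all $t\ge0$, we have $\Delta_k^v(t)\lesssim_Bk^2(1+t)^{4/3+2\de}$.
\end{lemm}

\begin{proof}
We have $\cA u_k^v=ikJ$, where the current
$$
J=\frac1{2\sqrt L}\sum_{p+q=k}\chi(p,q)\,v_\a\Ga_{\a\b\ga}u_p^\b u_q^\ga
$$
belongs to the second chaos. Let $0<\la\le1$, and put
$$
f=(\la-\cL)^{-1}J,\qquad X=\re\ip Jf,\qquad E_0=\la^{2/3}.
$$
By \eqref{eq:upper} and \eqref{eq:sum}, the part of $J$ with $|p|\vee|q|\le Q$ has norm $\lesssim_BQ^{1/2}$. Hence $\|J\|_{*,E_0}\lesssim_BE_0^{-1/4}$. Proposition \ref{prop:main} and \eqref{eq:energy} give
$$
W(E;f)\lesssim_BE^{1/4-\de}\big(X^{1/2}+E_0^{-1/4}\big),\qquad E\ge E_0 .
$$

For $Q=2^nE_0$ with $n\ge1$, consider the two-particle states with $Q/2<|p|\vee|q|\le Q$. The projection of $f$ onto their span has norm at most $2Q^{-1}W(BQ;f)$. For the part of $J$ with $|p|\vee|q|\le E_0$, we use $\|f\|^2\le X/\la$. Summing over $Q$, we obtain
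$$
X\lesssim_BE_0^{1/2}\la^{-1/2}X^{1/2}+E_0^{-1/4-\de}\big(X^{1/2}+E_0^{-1/4}\big).
$$
Therefore $X\lesssim_B\la^{-1/3-2\de}$.

The martingale part of $u_k^v$ in \eqref{eq:galerkin} has variance $k^2t$. Applying \eqref{eq:additive} to $J$ with $T=1+t$, we get
$$
\Delta_k^v(t)\lesssim_Bk^4t^2+k^2t+k^2(1+t)^{4/3+2\de}.
$$
This proves the lemma when $k^2t\le1$. In the opposite case, we use $\Delta_k^v\le4$.
\end{proof}

\begin{lemm}\label{lem:lower}
Let $|k|\le1$. For all $t>0$, we have
\begin{equation}\label{eq:average}
\E\Big|\frac1t\int_0^tu_k^v(s)ds\Big|^2\lesssim_B\frac{|k|^{-3/2-4\de}}t .
\end{equation}
Moreover, there exists $k_0=k_0(\de,K,B)>0$ such that $\Delta_k^v(t)\gtrsim_B|k|^{14\de}$ whenever $|k|\le k_0$ and $t\ge|k|^{-3/2}$.
\end{lemm}

\begin{proof}
Put $\Omega=|k|^{3/2-3\de}$ and $E_0=(2\Omega)^{2/3}\ge|k|$. Let $\re\zeta>0$ and $|\zeta|\le2\Omega$. We set $f=(\zeta-\cL)^{-1}u_k^v$ and $X=\re\ip{u_k^v}f$. Since $\ip{u_k^v}f=\sum_\a v_\a\ip1{D_k^\a f}$, Proposition \ref{prop:main} and \eqref{eq:energy} give
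$$
X\le|k|^{-1}W(E_0;f)\lesssim_B|k|^{-3/4-2\de}\big(X^{1/2}+|k|^{-3/4}\big).
$$
Hence
\begin{equation}\label{eq:density}
\re\ip{u_k^v}{(\zeta-\cL)^{-1}u_k^v}\lesssim_B|k|^{-3/2-4\de}.
\end{equation}
For $t\ge|k|^{-3/2}$, this and \eqref{eq:additive} imply \eqref{eq:average}. For smaller $t$, the bound \eqref{eq:average} is trivial.

Let $\varrho$ be the spectral measure of $u_k^v$. It is a probability measure, and
$$
\Delta_k^v(t)=2\int(1-\cos\om t)\varrho(d\om).
$$
Letting $\re\zeta\downarrow0$ in \eqref{eq:density} and using \eqref{eq:poisson}, we see that $\varrho$ has a density $\lesssim_B|k|^{-3/2-4\de}$ on $[-\Omega,\Omega]$. On the other hand, Lemma \ref{lem:upper} gives
$$
\varrho(|\om|>\Omega)\le\frac\Omega2\int_0^{2/\Omega}\Delta_k^v(t)dt\lesssim_Bk^2\Omega^{-4/3-2\de}\le|k|^\de .
$$
Thus $\varrho([-\Omega,\Omega])\ge\frac12$ for $|k|\le k_0$, provided $k_0$ is small.

Let $t\ge|k|^{-3/2}\ge1/\Omega$ and $0<\eta\le1$. The set $\{|\om|\le\Omega\,;\,1-\cos\om t\le\eta\}$ has Lebesgue measure $\lesssim\eta^{1/2}\Omega$. Its $\varrho$-measure is therefore $\lesssim_B\eta^{1/2}|k|^{-7\de}$. This is at most $\frac14$ if $\eta$ is a sufficiently small constant times $|k|^{14\de}$. For this $\eta$, we have $\Delta_k^v(t)\ge\eta/2$.
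\end{proof}

\subsection{Proofs of the main theorems}\label{sec:5.3}

Given $\e>0$, we take $\de=(\e\wedge1)/14$ and let $B_0$ be as in Proposition \ref{prop:main}.

\begin{proof}[Proof of Theorem \ref{thm:2}]
By Theorem \ref{thm:FH}, each Fourier mode of $u^N$ converges in probability to that of $u$, locally uniformly in time. Its law at a fixed time is a Gaussian law which does not depend on $N$. Hence the second moments in Lemmas \ref{lem:upper} and \ref{lem:lower} converge as $N\to\infty$. These lemmas give the three assertions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
We use the following result of Wei \cite[Theorem 1.3]{W}. Let $\mathcal H$ be an m-accretive operator on a Hilbert space, and suppose that $\|(\mathcal H-i\om)f\|\ge\Psi\|f\|$ for all $\om\in\R$ and $f\in\Dom(\mathcal H)$. Then $\|e^{-t\mathcal H}\|\le e^{\pi/2-t\Psi}$ for $t\ge0$.

We apply it to $-\cL$ on the functions with mean zero. By Proposition \ref{prop:gap},
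$$
|\ip G{e^{t\cL}F}|\le e^{\pi/2}\exp\big(-cL^{-3/2-2\de}t\big)\|G\|\|F\|
$$
for such functions, with $c>0$ independent of $N$. Let $F$ and $G$ be bounded continuous functions of finitely many modes. By Theorem \ref{thm:FH}, the left hand side converges to $|\ip G{T_tF}_{L^2(\mu_L)}|$ as $N\to\infty$. These functions are dense, so we obtain \eqref{eq:gap} and the upper bound on $\tau_L$.

For the lower bound, take $k=2\pi/L$. We have
$$
\|T_tu_k^v\|\ge1-\tfrac12\Delta_k^v(t).
$$
By Lemma \ref{lem:upper}, after the limit $N\to\infty$, the right hand side is at least $\frac34$ when $L$ is large and $t\le cL^{3/2-3\de}$. The same lower bound on $\|T_tF\|/\|F\|$ then holds with $F$ equal to the real part or to the imaginary part of $u_k^v$. Hence $\tau_L\ge cL^{3/2-3\de}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:3}]
The function $\bar h(t,\cdot)$ is the primitive of $u(t,\cdot)$ with zero mean, and the law of the process $u$ is invariant under translations in space. Parseval's identity therefore gives
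$$
\E\big|v\cdot\big(\bar h(t,x)-\bar h(0,x)\big)\big|^2=\frac1L\sum_{k\in\Z_L}\frac{\Delta_k^v(t)}{k^2}.
$$
We use Lemmas \ref{lem:upper} and \ref{lem:lower} after the limit $N\to\infty$. For $t\ge1$, the right hand side is
$$
\lesssim_B\int_\R\min\{k^{-2},t^{4/3+2\de}\}\,dk\lesssim t^{2/3+\de}.
$$

For the lower bound, we keep only the momenta $k\in[2\pi t^{-2/3},4\pi t^{-2/3}]$. Since $t\le L^{3/2}$, there are at least $\frac12Lt^{-2/3}$ of them. They satisfy $t\ge k^{-3/2}$, and also $k\le k_0$ when $t$ is large. Hence the sum is
$$
\gtrsim_Bt^{-2/3}\big(t^{-2/3}\big)^{14\de-2}\ge t^{2/3-\e}.
$$
\end{proof}

\end{document}
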